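\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\cA}{\mathcal A}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cW}{\mathcal W}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fb}{\mathfrak b}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fo}{\mathfrak o}
\newcommand{\fp}{\mathfrak p}
\newcommand{\Sp}{\operatorname{Sp}}
\newcommand{\disc}{\operatorname{disc}}
\newcommand{\Nm}{\mathrm N}

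\begin{document}

\title[Salem numbers and symplectic polynomials]{Salem numbers and the symplectic polynomials of pseudo-Anosov maps on a fixed surface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The dilatation of a pseudo-Anosov map on the closed surface of genus $g\ge2$ has degree at most $6g-6$. We prove that these dilatations have positive upper density among all Salem numbers of degree $6g-6$. We also prove that, for every $\varepsilon>0$ and all large $R$, they form a proportion at least $(\log R)^{-\varepsilon}$ of such Salem numbers below $R$. Both statements follow from a theorem on the symplectic polynomial of Birman, Brinkmann and Kawamuro. That theorem holds in every stratum where this polynomial has degree at least four, and it allows the roots other than the dilatation and its inverse to be placed in any prescribed open set.
\end{abstract}

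\maketitle

\section{Introduction}\label{sec:intro}

Let $S$ be an orientable surface of genus $g$, closed or punctured, and let $F:S\to S$ be a pseudo-Anosov (pA) map with dilatation $\lambda$. The invariant foliations of $F$ define a flat structure, which lies in a stratum of Abelian or quadratic differentials. Birman, Brinkmann and Kawamuro \cite{BBK} approached the question of which numbers occur as dilatations by attaching integer polynomials to $F$; see also \cite{DK}. We shall be concerned with their \emph{symplectic polynomial} $s(x)$. Fill in the punctures. If the foliations are orientable, $s(x)$ is the characteristic polynomial of $F$ on first homology. Otherwise it is the characteristic polynomial on the anti-invariant homology of the orientation cover. In either case the sign of the action is chosen to make $\lambda$ a root. The polynomial is palindromic, and its degree $2m$ depends only on the stratum. For the principal stratum of a closed surface, $2m=6g-6$.

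Which polynomials occur on a given surface? Two restrictions on $\lambda$ are classical: its degree is at most $2m$ \cite{Th}, and it is a unit whose conjugates lie in the annulus $\lambda^{-1}\le|z|\le\lambda$ \cite{Fr}. See \cite[\S10]{Ma} for the history of the problem. When the surface is fixed, these restrictions are far from sufficient. The number of palindromic integer polynomials of degree $2m$ with a dominant real root below $R$ has order $R^{m(m+1)/2}$. By \cite{EM}, the closed surface with $3g-3=m$ has only $O(R^{2m}/\log R)$ dilatations below $R$. So almost none of the candidates occur; compare \cite{BRW}.

We will show that the situation changes when $\lambda$ is the only large root. The best known numbers of this kind are the \emph{Salem numbers}, whose conjugates other than $\lambda^{\pm1}$ lie on the unit circle. Shin \cite{Sh} constructed Salem dilatations of degree $2g$ in genus $g$. Pankau \cite{Pa} proved that every Salem number has a power which is a dilatation on some surface. Strenner determined the degrees that occur on each closed surface \cite{St1} and showed that conjugates of dilatations are dense in $\mathbb C$ \cite{St2}. Lanneau and Liechti \cite{LL} reached degree $6g-6$ with Thurston's construction. We know of no earlier result that realizes a substantial proportion of the Salem numbers of maximal degree on one surface, or even one such number in every genus.

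Fix a connected component $\cQ$ of a stratum of Abelian differentials, or of quadratic differentials with at most simple poles, for which $m\ge2$. Let $U$ be a non-empty bounded open subset of the space of real monic palindromic polynomials of degree $2m-2$. A polynomial has \emph{shape} $U$ if it equals
$$(x-\lambda)(x-\lambda^{-1})\,q(x),\qquad \lambda>1,\quad q\in U.$$
There are $O(R^m)$ integer polynomials of shape $U$ with $\lambda\le R$, because each is determined by $m$ coefficients of size $O(R)$. Let $N(R)$ be the number of them that are irreducible and are the symplectic polynomial of a pA map in $\cQ$ with dilatation $\lambda$.

\begin{theorem}\label{thm:main}
For every $\cQ$ and $U$ as above, the following hold.
\begin{enumerate}
\item There are pA maps in $\cQ$ whose symplectic polynomial is irreducible and has shape $U$.
\item For every $\varepsilon>0$ and all sufficiently large $R$, we have $N(R)\ge R^m(\log R)^{-\varepsilon}$.
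\item The realized polynomials have positive upper density:
$$\limsup_{R\to\infty}\frac{N(R)}{R^m}>0.$$
\end{enumerate}
\end{theorem}

The theorem does not characterize the dilatations on a given surface. We also do not know whether the upper limit in (3) can be replaced by a lower limit. The constants in (2) and (3) are ineffective.

Our maps are products of Dehn twists about long curves. Each twist acts on homology by a transvection, and the product has only one large eigenvalue. When the last curve varies, the symplectic polynomial runs through values of a norm form. A single norm form misses almost every polynomial, so we vary the earlier curves as well and prove that the different norm forms seldom take the same value.

Several ideas are borrowed. Realizing a twist as an affine shear goes back to Thurston \cite{Th}. Strenner \cite{St1,St2} described the small eigenvalues of a product of large twists by a product of projections. Bourgain and Fuchs \cite{BF} obtained positive density for Apollonian packings from a family of binary quadratic forms. The threshold $(\log R)^{\log2}$ that appears below is the one found for the forms $x^2+dy^2$ by Green and Soundararajan \cite{GS}.

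Part (1) is proved in \S\ref{sec:one}, where we also build the families of maps needed later. Parts (2) and (3) are proved in \S\ref{sec:two}. The consequences for Salem numbers and trace fields are in \S\ref{sec:app}. Throughout, $c$ and $C$ denote positive constants that may change from line to line.

\section{Proof of Part (1) of Theorem~\ref{thm:main}}\label{sec:one}

In \S\ref{ss:prelim} we find a large supply of simple closed curves, and in \S\ref{ss:words} we compute the symplectic polynomial of a product of twists about them. In \S\ref{ss:roots} we steer the small roots into $U$, which proves Part (1). In \S\ref{ss:many} we show that there are more such products than there are polynomials for them to have. This surplus will give Part (3).

\subsection{Preliminaries}\label{ss:prelim}
Fix a flat surface $X\in\cQ$ of area one, with singular set $\Sigma$. Let $\tilde X$ be its orientation cover, with involution $\iota$, and let $\tilde\Sigma$ be the preimage of $\Sigma$. Let $V'$ and $V$ be the anti-invariant parts of $H^1(\tilde X,\tilde\Sigma;\R)$ and $H^1(\tilde X;\R)$. Let $\Lambda\subset V$ be the lattice of Poincar\'e duals of the classes $c-\iota c$, with $c\in H_1(\tilde X;\Z)$. If $\cQ$ consists of Abelian differentials, take instead $\tilde X=X$, the full cohomology groups, and $\Lambda=H^1(X;\Z)$.

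Then $\dim V=2m$, and $\langle v,w\rangle=\int_Xv\wedge w$ is a symplectic form on $V$ which is integral on $\Lambda$. We use the same letter for a vector of $V'$ and for its image in $V$. Put
$$\tau_v(w)=w+\langle w,v\rangle v.$$

Triangulate $X$ by saddle connections. Each $v\in V'$ is represented by a closed one-form which is constant on every triangle of $\tilde X$. If it vanishes on no triangle, it defines a measured foliation $\cF(v)$ of $X$. If $v\wedge w>0$ on every triangle, then $v+iw$ defines a flat structure $X(v,w)$ with singular set $\Sigma$. Write $X=X(\xi,\eta)$ and set
$$e_1=\xi,\qquad e_2=\eta,\qquad e_3=\xi+\eta,\qquad e_4=\xi+2\eta.$$
Choose a closed convex cone $C_i\subset V'$ with $e_i$ in its interior. Take these cones so narrow that, for $i\ne j$ and non-zero $v\in C_i$, $w\in C_j$, the form $v\wedge w$ has the sign of $\langle e_i,e_j\rangle$ on every triangle. The resulting flat structures all lie in $\cQ$. On each cone the norms of $V'$ and $V$ are comparable. Choose also an open cone $D_i\ni e_i$ whose closure lies, apart from the origin, in the interior of $C_i$.

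\begin{definition}
A \emph{twist vector of type $i$} is a vector $v\in D_i$ for which the regular leaves of $\cF(v)$ form a single cylinder of height one. Its image in $V$ is dual to the lifted core of the cylinder, and so lies in $\Lambda$.
\end{definition}

We use a theorem of Delecroix, Goujard, Zograf and Zorich \cite[\S\S1--2]{DGZZ}. Let $\mathcal B$ be a relatively compact coordinate box in $\cQ$. Among the square-tiled surfaces in the dilate $T\mathcal B$, the proportion with exactly one horizontal cylinder converges, as $T\to\infty$, to a constant that depends only on $\cQ$. The constant is positive, since every component contains a one-cylinder surface \cite{Zo}.

\begin{lemma}\label{lem:supply}
Let $D\subset D_i$ be a non-empty open cone. There is $c>0$ such that, for all large $T$, the cone $D$ contains at least $cT^{2m}$ twist vectors that satisfy $cT\le|v|\le T$ and are pairwise non-proportional in $V$.
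\end{lemma}

\begin{proof}
Apply the theorem to a product box of surfaces $X(w,y)$ with $y\in D$. The number of horizontal cylinders depends only on $y$. Hence $\cF(y)$ has one cylinder for a positive proportion of the lattice points $y$ in a box of size $T$, and these points have $\gg T^{2m}$ distinct images in $V$. Each of them is $av$, where $v$ is a twist vector and $a\in\frac12\Z$ is the height. Only $O(K^{1-2m}T^{2m})$ points of $\frac12\Lambda$ in the box are more than $K$ times a primitive vector. Discard these for a large fixed $K$, keep one point on each remaining ray, and rescale $T$.
\end{proof}

\subsection{Words in Dehn twists}\label{ss:words}
If $v\in D_i$ is long and $w\in C_j$ with $j\ne i$, then
\begin{equation}\label{eq:long}
\tau_v^{\pm1}w=\pm\langle w,v\rangle\bigl(v+O(|v|^{-1})\bigr),\qquad|\tau_v^{\pm1}w|\asymp|v|^2|w|.
\end{equation}
Thus the direction of $\tau_v^{\pm1}w$ is within $C|v|^{-2}$ of that of $v$. A \emph{letter} is a twist vector whose length exceeds a fixed large constant. We choose the constant so that $\tau_v^{\pm1}$ sends $C_j$ into $C_i$ or $-C_i$, at least doubles lengths there, and at least halves distances between directions.

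A \emph{word} is a sequence $v_1,\dots,v_n$ of letters of types $2,1,2,1,\dots,2,1$, possibly followed by a letter of type $3$, or by letters of types $3,4$. Its \emph{matrix} is
$$A=\tau_{v_n}^{\pm1}\cdots\tau_{v_1}^{\pm1},$$
where the exponent is $-1$ exactly for the letters of type $1$. We write $s_A(x)$ for the characteristic polynomial of $A$ on $V$.

\begin{proposition}\label{prop:pA}
The matrix $A$ of a word has eigenvectors $v_+$ and $v_-$ with eigenvalues $\lambda>1$ and $\lambda^{-1}$. They lie in the cones $C_i$ of the last and first letters respectively. There is a pA map in $\cQ$ with dilatation $\lambda$ and symplectic polynomial $s_A$.
\end{proposition}

\begin{proof}
Let $v$ be a letter of type $i$. The core of its cylinder has trivial holonomy, so the Dehn twists about it lift to $\tilde X$. Let $T_v$ be the twist whose lift acts on cohomology by $\tau_v$.

Take $w\in\pm C_j$ with $j\ne i$. In the flat structure defined by $w$ and $v$, the surface is a single cylinder of height one and circumference $|\langle w,v\rangle|$. The twist is therefore represented by an affine shear. Hence, up to isotopy relative to $\Sigma$,
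\begin{equation}\label{eq:shear}
T_v^{\pm1}\cF(w)=\cF(\tau_v^{\pm1}w).
\end{equation}

The exponents were chosen so that each factor of $A$ sends the cone of the cyclically preceding letter into the cone of its own letter. Brouwer's theorem gives $v_+$, with eigenvalue $\lambda>1$. In the same way $A^{-1}$ sends $C_2$ into $\pm C_2$ and has an eigenvector $v_-$ there. Since $\langle v_+,v_-\rangle\ne0$, we have $Av_-=\lambda^{-1}v_-$.

Let $F$ be the corresponding product of twists. By \eqref{eq:shear}, applied to $F$ and $F^{-1}$, it scales $\cF(v_+)$ and $\cF(v_-)$ by $\lambda$ and $\lambda^{-1}$. A marked flat structure is determined by its two measured foliations \cite{GM}. So $F$ is isotopic, relative to $\Sigma$, to an affine pA map of $X(v_+,v_-)\in\cQ$. The isotopy lifts, and the lifted map acts on $V$ by $A$.
\end{proof}

\subsection{The remaining roots}\label{ss:roots}
From now on we work in $V$. The roots of $s_A$ other than $\lambda^{\pm1}$ are the eigenvalues of $A$ on $v_+^\perp/\R v_+$. When $\langle w,w'\rangle\ne0$, define the \emph{transport}
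$$\Pi(w,w'):\ w^\perp/\R w\ \cong\ \{w,w'\}^\perp\ \cong\ w'^\perp/\R w'.$$
It is symplectic and depends smoothly on the two directions. If $w'=\tau_v^{\pm1}w$ and $\langle w,v\rangle\ne0$, then $\tau_v^{\pm1}$ fixes $\{w,w'\}^\perp$ pointwise, and so it induces $\Pi(w,w')$. A word therefore acts on these quotients by the product of the transports along an orbit.

Let $V_0=\{\xi,\eta\}^\perp$, which maps isomorphically onto each $e_i^\perp/\R e_i$. Identify $w^\perp/\R w$ with $V_0$ by means of $\Pi(w,\xi)$ if $w\in C_2$, and by means of $\Pi(w,\eta)$ on the other three cones. Transports between different cones now form a compact subset of $\Sp(V_0)$, and those between the $e_i$ are the identity. For an initial segment $\mathbf w$ of a word, let $k(\mathbf w)\in\Sp(V_0)$ be the product of the transports along the orbit of $\xi$.

Choose $q_0\in U$ with simple, transcendental roots. Choose $k_0\in\Sp(V_0)$ with characteristic polynomial $q_0$, and a small relatively compact open neighborhood $\cN$ of $k_0$.

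\begin{lemma}\label{lem:correct}
There is a finite set $\cW$ of strings of letters, of types $1,2,\dots,2,1$, with the following property. Let $\mathbf w$ be empty, or a word ending in type $1$ with $k(\mathbf w)\in\cN$. For every letter $y$ of type $2$ there is $\mathbf c\in\cW$ with $k(\mathbf wy\mathbf c)\in\cN$.
\end{lemma}

\begin{proof}
For small $a\in V_0$ and $|t|\le1$, consider the closed chain $\xi,\ \eta,\ \xi+a,\ \eta+ta,\ \xi$. Along its four steps, a vector $z\in V_0$ is represented by
$$z,\qquad z+\langle z,a\rangle\eta,\qquad z+\langle z,a\rangle(\eta-t\xi-ta),\qquad z-\langle z,a\rangle(t\xi+2ta).$$
So the product of the transports is the transvection $z\mapsto z-2t\langle z,a\rangle a$. Every element of $\Sp(V_0)$ is a product of such transvections.

After $\mathbf wy$, the direction $w$ of the orbit and the element $k(\mathbf wy)$ lie in a fixed compact set. For each point of this set, choose a chain that goes from $w$ to $\xi$ and then around closed chains as above, so that the total product becomes $k_0$. By Lemma~\ref{lem:supply} and \eqref{eq:long}, the orbit under a suitable string of long letters follows this chain as closely as we like. That string brings the product into $\cN$, and it does so for all nearby points too. Compactness finishes the proof.
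\end{proof}

Now fix a small $\varepsilon_0$, depending on $\cW$. A letter of type $i$ is \emph{fine} if its length is at least $1/\varepsilon_0$ and its direction is within $\varepsilon_0$ of $e_i$. Fix a fine letter $y_0$ of type $2$. A \emph{prefix} is a word
$$y_0\mathbf c_0\,y_1\mathbf c_1\cdots y_n\mathbf c_n,$$
where $y_1,\dots,y_n$ are any letters of type $2$ and each $\mathbf c_j$ is chosen by Lemma~\ref{lem:correct}. A word is \emph{controlled} if it consists of a prefix followed by at least $2$ and at most $8m+2$ fine letters.

\begin{proposition}\label{prop:control}
If $\cN$ and $\varepsilon_0$ are small enough, the matrix $A$ of every controlled word has the following properties.
\begin{enumerate}
\item The polynomial $s_A$ is irreducible and has shape $U$. Its roots other than $\lambda^{\pm1}$ are close to those of $q_0$.
\item The matrix $A$ has a complex symplectic eigenbasis in a fixed compact set of bases.
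\item $\lambda\asymp|A\xi|$.
\end{enumerate}
\end{proposition}

\begin{proof}
The last letter is fine, so the direction of $v_+$ is within $O(\varepsilon_0)$ of some $e_i$. The first letter is also fine. Hence the first transports on the orbits of $v_+$ and $\xi$ are both $I+O(\varepsilon_0)$, and after $j$ letters the directions of the two orbits are $O(2^{-j}\varepsilon_0)$ apart. This gives (3).

The partial products along the orbit of $\xi$ are bounded in terms of $\cW$ and $\cN$. The errors are summable, so the total products along the two orbits differ by $O(\varepsilon_0)$. Each letter after the prefix contributes a transport $I+O(\varepsilon_0)$. Thus $A$ acts on $v_+^\perp/\R v_+$ by an element within $O(\varepsilon_0)$ of $\cN$. Since $v_+$ and $v_-$ lie in different cones, we obtain (2), and all of (1) except irreducibility.

Suppose that $s_A$ has a non-constant monic integer factor that does not vanish at $\lambda$. This factor has bounded coefficients and constant term $\pm1$, so it belongs to a fixed finite set. No member of that set vanishes at $0$ or at a root of $q_0$. But $\lambda$ is large, so every root of the factor is close to one of those points. This is a contradiction.
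\end{proof}

Propositions~\ref{prop:pA} and~\ref{prop:control} prove Part (1) of Theorem~\ref{thm:main}.

\subsection{Counting controlled words}\label{ss:many}

\begin{proposition}\label{prop:surplus}
There is $\sigma>0$ such that, for an unbounded set of $G$, prefixes give at least $G^{m+\sigma}$ distinct matrices $A_0\in\Sp(\Lambda)$ with $G\le|A_0\xi|<2G$.
\end{proposition}

\begin{proof}
For a letter $y$ of type $2$, let $B_y\subset\mathbb P(V)$ be the ball of radius $C|y|^{-2}$ about its direction, with $C$ as in \eqref{eq:long}. We claim that there are finite sets $Y$ of such letters, with disjoint balls, for which $\sum_{y\in Y}|y|^{-2m}$ is arbitrarily large.

Non-proportional lattice vectors of length at most $T$ have directions $\gg T^{-2}$ apart. So a fixed positive proportion of the letters that Lemma~\ref{lem:supply} provides at scale $T$ have disjoint balls. These letters contribute at least a fixed constant to the sum. Their doubled balls have total measure $O(T^{2m}T^{-2(2m-1)})=O(T^{2-2m})$, which is small because $m\ge2$. Now take rapidly increasing scales $T_1,\dots,T_J$. At each scale, first discard the letters whose directions lie in the doubled balls of earlier scales. This removes at most half of them. The sum is then $\gg J$, which proves the claim.

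Form all prefixes with $y_1,\dots,y_n\in Y$. By \eqref{eq:long},
$$2^n\ll|A_0\xi|\ll K^n\prod_j|y_j|^2,$$
where $K$ does not depend on $Y$. Given $A_0$ and the strings $\mathbf c_j$, the disjointness of the balls determines $y_n,\dots,y_1$ in turn. Thus each matrix arises at most $|\cW|^{n+1}$ times. Choose $Y$ with $\sum|y|^{-2m}\ge4K^m|\cW|$. Then the sum of $|A_0\xi|^{-m}$ over the distinct matrices is $\gg4^n$.

The numbers $|A_0\xi|$ occupy $O(n)$ dyadic intervals. For large $n$, one of these intervals $[G,2G)$ therefore accounts for at least $2^nG^m$ matrices. Since $G\le e^{Cn}$, the proposition follows.
\end{proof}

\begin{definition}\label{def:family}
Let $\cG$ be a set of prefixes with distinct matrices $A_0$, all satisfying $G\le|A_0\xi|<2G$. Let $b'\ge b$ be large. The associated \emph{family} $\cA$ consists of the words formed by a member of $\cG$, then $8m$ fine letters at scale $b$, then one fine letter $\beta$ of type $3$ at scale $b'$. The fine letters range over sets given by Lemma~\ref{lem:supply}. The \emph{height} of $\cA$ is $H=Gb^{16m}b'^2$.
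\end{definition}

Every member of $\cA$ is controlled and has $\lambda\asymp H$, and
\begin{equation}\label{eq:size}
|\cA|\asymp|\cG|\,(H/G)^m.
\end{equation}
The direction of $A\xi$ determines the last letter up to $O(1)$ choices. Repeating this observation, we see that each matrix occurs $O(1)$ times in $\cA$. We will denote members of $\cA$ by their matrices.

\section{Proof of Parts (2) and (3) of Theorem~\ref{thm:main}}\label{sec:two}

We add one more letter to the words of a family and count the resulting polynomials. In \S\ref{ss:norm} we identify the norm form and state the main estimate. In \S\ref{ss:tools} we collect some tools, and in \S\ref{ss:good} we discard atypical words. Coincidences between polynomials are bounded in \S\ref{ss:within} and \S\ref{ss:between}. The theorem is deduced in \S\ref{ss:end}.

Fix positive numbers $\kappa,\theta,B$ and a small $\varepsilon>0$. Implied constants may depend on them. Let $\cA$ be a family of large height $H$, and let $R$ be such that
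\begin{equation}\label{eq:range}
b\ge H^\kappa,\qquad H\le(\log R)^B.
\end{equation}
Put $r=c\sqrt{R/H}$ with $c$ small. Let $\Gamma$ be a set of $\asymp r^{2m}$ fine letters of type $4$ at scale $r$. For $A\in\cA$ and $\gamma\in\Gamma$, the matrix $\tau_\gamma A$ comes from a controlled word, and its characteristic polynomial is counted by $N(R)$. The symbol $\ell$ will always denote a rational prime.

\subsection{A norm form}\label{ss:norm}
Write $s_A(x)=x^mP_A(u)$, where $u=x+x^{-1}$. Define
$$\cO=\Z[x]/(s_A),\qquad\fo=\Z[u]/(P_A).$$
Their fields of fractions form a quadratic extension $L/K$, whose character we call $\chi$. Its involution is $\bar x=x^{-1}$. Through $A$, the space $\Lambda\otimes\Q$ is a line over $L$.

Since $\tau_\gamma-I$ has rank one,
\begin{equation}\label{eq:rankone}
s_{\tau_\gamma A}(x)=s_A(x)\bigl(1-\langle(x-A)^{-1}A\gamma,\gamma\rangle\bigr).
\end{equation}
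Let $\gamma_i,\gamma_i^*$ be the coordinates of $\gamma$ in a symplectic eigenbasis with eigenvalues $x_i,x_i^{-1}$, and let $u_i=x_i+x_i^{-1}$. Then \eqref{eq:rankone} becomes
\begin{equation}\label{eq:norm}
P_{\tau_\gamma A}=P_A+Q_A(\gamma),\qquad Q_A(\gamma)=-\sum_{i=1}^m\gamma_i\gamma_i^*\,(x_i-x_i^{-1})\frac{P_A(u)}{u-u_i}.
\end{equation}
Regard $Q_A(\gamma)$ as an element of $K$. It is non-zero for $\gamma\ne0$, and
$$Q_A(\alpha\gamma)=\alpha\bar\alpha\,Q_A(\gamma)\qquad(\alpha\in L).$$
We also set $\Delta(A,\gamma)=\det(\gamma,A\gamma,\dots,A^{2m-1}\gamma)$, so that $|\Delta|=[\Lambda:\cO\gamma]$.

Let $\ell_0$ be a large constant, to be fixed in Lemma~\ref{lem:good}. It will exceed $8m$ and the discriminant of the form on $\Lambda$. A prime $\ell$ is \emph{bad} for $A$ if $\ell\le\ell_0$ or $\ell\mid\disc s_A$, and \emph{good} otherwise.

A \emph{ramified pair} is a pair $(\ell,a)$ with $\ell>\ell_0$, $a=\pm2$ and $\ell\mid P_A(a)$. Its prime is bad. Let $\rho$ be the number of ramified pairs, so that $2^\rho=H^{o(1)}$. For such a pair, a norm $\alpha\bar\alpha$ from $\cO_\ell=\cO\otimes\Z_\ell$ takes a square value at $u=a$ modulo $\ell$. Hence the set
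$$\{Q_A(\gamma)(a)\bmod\ell\ :\ \gamma\in\Lambda,\ \ell\nmid\Delta(A,\gamma)\}$$
is either empty or a single orbit of the non-zero squares. We call it the \emph{class} of $A$ at $(\ell,a)$. It contains at most half of $\F_\ell$.

\begin{definition}
Two members of $\cA$ are \emph{equivalent} if they have the same characteristic polynomial and the same class at every ramified pair. Let $M(A)$ be the number of members equivalent to $A$.
\end{definition}

\begin{proposition}\label{prop:main}
Suppose that at least $\theta|\cA|$ members of $\cA$ satisfy $M_1\le M(A)\le M_2$, where
$$M_1\ge H^m(\log R)^{-\log2+5m\varepsilon}.$$
Then
$$N(R)\gg R^m\min\Bigl\{1,\ \frac{|\cA|}{M_2(\log R)^{\log2+5m\varepsilon}}\Bigr\}.$$
\end{proposition}

\subsection{Primes and sieves}\label{ss:tools}
Put $z=\exp((\log R)^\varepsilon)$ and $y=r^\delta$, where $\delta$ is a small constant. A prime is \emph{medium} if it lies in $(z,y]$. Medium primes are good, by \eqref{eq:range}.

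We use the Siegel--Walfisz theorem for Hecke characters, in the following form. Fix $B'>0$. Let $\psi$ be a unitary Hecke character of a field of degree at most $2m$, trivial on the diagonal copy of $\R_{>0}$. Suppose that the discriminant of the field, the norm of the conductor and the archimedean parameters are all at most $(\log R)^{B'}$. Then, uniformly for $Y\ge z$,
\begin{equation}\label{eq:SW}
\sum_{z<\Nm\fp\le Y}\frac{\psi(\fp)}{\Nm\fp}=\mathbf 1_{\psi=1}\log\frac{\log Y}{\log z}+O\bigl((\log R)^{-B'}\bigr).
\end{equation}
This is the prime number theorem with the standard zero-free region \cite[Theorems 5.10, 5.13, 5.35]{IK}. The exceptional zero is controlled by the Brauer--Siegel theorem for fields of bounded degree \cite[Ch.~XVI]{La}. Prime ideals of degree greater than one may be omitted from the sum.

Let $a_\ell=\sum_{\Nm\fp=\ell}\chi(\fp)$, the sum being over primes of $K$. Taking $\psi=\chi$ gives
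\begin{equation}\label{eq:L}
L(1,\chi)\asymp\prod_{\ell_0<\ell\le y}\Bigl(1+\frac{a_\ell}\ell\Bigr)\asymp\prod_{\ell_0<\ell\le z}\Bigl(1+\frac{a_\ell}\ell\Bigr),\qquad L(1,\chi)^{\pm1}\ll(\log R)^{m\varepsilon}.
\end{equation}

\begin{lemma}\label{lem:sieve}
Let $\mathcal B\subset\R^n$ be a ball, with $n\le2m$. Let $\Xi$ be a lattice with a basis of vectors shorter than $r^{-1/3}$ times the radius of $\mathcal B$. For $\ell_0<\ell\le y$, let $\phi_\ell\ge0$ be a function on $\Xi/\ell\Xi$, with mean $\mathbb E\phi_\ell$.

Suppose that a set of \emph{special} primes, with product $H^{O(1)}$, is given. Suppose that for every other $\ell$ we have $\phi_\ell=1$ outside a set $Z_\ell$ of density at most $4m/\ell$. For $v\in\Xi$, let $d(v)$ be the product of the non-special $\ell$ with $v\in Z_\ell$. If $\delta$ is small, then
$$\sum_{v\in\Xi\cap\mathcal B,\ d(v)\le r^{1/10}}\ \prod_\ell\phi_\ell(v)\ \ll\ |\Xi\cap\mathcal B|\prod_\ell\mathbb E\phi_\ell.$$
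\end{lemma}

\begin{proof}
Fix $d=d(v)$, and fix the residue of $v$ modulo $d$ and modulo the special primes. The points of $\mathcal B$ with these residues are equidistributed to any further coprime modulus of size $y^{O(1)}$, with relative error $O(r^{-1/5})$. By Selberg's upper bound sieve \cite[Ch.~6]{IK}, the proportion of them that avoid all the remaining $Z_\ell$ is $\ll\prod(1-|Z_\ell|/\ell^n)$. Now sum over the residues and over $d$.
\end{proof}

Choose $A,A'\in\cA$ and $\gamma\in\Gamma$ independently and uniformly. Each fine letter ranges over a positive proportion of the lattice points in a box. For upper bounds on probabilities we may therefore let it range over the whole box. Write $\omega(d)$ for the number of prime factors of $d$.

\begin{lemma}\label{lem:mod}
\begin{enumerate}
\item Let $\Phi$ be a fixed integer polynomial in the entries of $A$ and $A'$ that does not vanish identically on $\Sp\times\Sp$. A squarefree $d$ divides $\Phi$ with probability $\ll C^{\omega(d)}/\min(d,\sqrt b)$.
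\item With probability $1-O(1/\ell_0+1/b)$, the polynomial $\Delta(A,\cdot)$ is non-zero modulo every $\ell>\ell_0$.
\item Given $\ell$ and $\theta'>0$, there is $j$ such that, for all large $H$, the probability that $\ell^j\mid\Delta(A,\gamma)$ is less than $\theta'$.
\end{enumerate}
\end{lemma}

\begin{proof}
Condition on the prefix and on $\beta$. Then $A=\tau_\beta\,\varphi(\mathbf v_2)\varphi(\mathbf v_1)A_0$, where $\varphi$ is a product of $4m$ transvections in variable vectors. Every symplectic matrix of size $2m$ is a product of at most $4m$ transvections. So $\varphi$ maps onto $\Sp$ over any algebraically closed field of zero or large characteristic.

(1) For all large $\ell$, it follows that $\Phi$ is a non-zero polynomial modulo $\ell$ in the variable letters, of bounded degree. It vanishes with probability $O(1/\min(\ell,b))$. The Chinese remainder theorem handles $d\le b$. A larger $d$ has a prime factor above $\sqrt b$ or a divisor in $(\sqrt b,b]$.

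(2) The matrices with no cyclic vector are the irregular elements of $\Sp$, which have codimension three \cite{Ste}. Off a proper subvariety of its source, the fibers of $\varphi$ have the expected dimension. The locus where both $\mathbf v_1$ and $\mathbf v_2$ lie in this subvariety has codimension at least two. Hence the locus $Z$ where $A$ has no cyclic vector has codimension at least two, over $\Q$ and modulo all large primes. It is cut out by equations of bounded degree with coefficients $H^{O(1)}$. The primes $\ell_0<\ell\le b$ contribute $O(\sum\ell^{-2})$.

For $\ell>b$ we use Ekedahl's argument \cite{Ek}. Fix all coordinates but one. With probability $1-O(1/b)$, the resulting line misses $Z$ over $\bar\Q$. In that case it can meet $Z$ modulo $\ell$ only if $\ell$ divides a certain non-zero integer of size $H^{O(1)}$. This leaves $O(1)$ primes above $b$. Each contributes $O(1/b)$, unless the whole line lies in $Z$ modulo $\ell$. The latter is a condition of the same kind, of codimension at least two, on the other coordinates. Induct on the number of coordinates.

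(3) For each value of $(A_0,\tau_\beta)$ in the compact group $\Sp(\Lambda\otimes\Z_\ell)^2$, the function $\Delta$ is a non-zero polynomial in $(\mathbf v_1,\mathbf v_2,\gamma)$. The $\ell$-adic measure of the set where $\ell^j\mid\Delta$ is continuous in $(A_0,\tau_\beta)$ and decreases to zero. By Dini's theorem it does so uniformly.
\end{proof}

\subsection{Typical pairs}\label{ss:good}
Let $\omega(A,\gamma)$ be the number of primes in $(\ell_0,y]$ that divide $\Delta=\Delta(A,\gamma)$.

\begin{definition}
Let $C_0$ be a large constant. A pair $(A,\gamma)\in\cA\times\Gamma$ is \emph{typical} if the following hold.
\begin{enumerate}
\item[(T1)] The sum of $1/\ell$ over the bad primes $\ell>\ell_0$ is at most $1$.
\item[(T2)] In the eigenbasis of Proposition~\ref{prop:control}, every coordinate of $\gamma$ has modulus between $r/C_0$ and $C_0r$.
\item[(T3)] The part of $\Delta$ composed of primes $\ell\le\ell_0$ is at most $C_0$. No other bad prime divides $\Delta$, and no prime in $(\ell_0,y]$ divides it twice.
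\item[(T4)] The primes in $(\ell_0,y]$ that divide $\Delta$ have product at most $r^{1/20}$. Their number is at most $(1+3m\varepsilon)\log\log R$, and at least $(1-2\varepsilon)\log\log R$ of them are medium.
\end{enumerate}
\end{definition}

At a good prime, $\cO$ is maximal and unramified, so $\Lambda$ is locally free of rank one. Let $\fg=\fg(A,\gamma)$ be the ideal, supported at good primes, with $\cO\gamma=\fg\Lambda$ at every good prime. Its norm is the good part of $|\Delta|$. Over an unramified extension of $\Z_\ell$ we may take the eigenbasis in \eqref{eq:norm} to be a basis of $\Lambda$. This shows that
\begin{equation}\label{eq:ideal}
Q_A(\gamma)\cO=\fg\bar\fg\qquad\text{at every good prime.}
\end{equation}

\begin{lemma}\label{lem:good}
The constants $\ell_0,C_0,\delta$ can be chosen so that a pair is typical with probability at least $1-\theta/2$.
\end{lemma}

\begin{proof}
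Apply Lemma~\ref{lem:mod}(1) to $\disc s_A$, which has $O(1)$ prime factors above $\sqrt b$. The sum in (T1) then has mean $O(1/\ell_0)+o(1)$. If $\Delta(A,\cdot)$ is non-zero modulo a bad prime $\ell$, then $\ell\mid\Delta$ with probability $O(1/\ell)$. For good $\ell\le y$, we have $\ell^2\mid\Nm\fg$ with probability $O(\ell^{-2})$. With Lemma~\ref{lem:mod}(2) and (3), this gives (T1) and (T3), if we choose first $\ell_0$ and then $C_0$. Condition (T2) fails only near finitely many hyperplanes.

For (T4), fix $A$ and let $\gamma$ range over a box. Let $n_\ell\le2m$ be the number of primes of $L$ of norm $\ell$. For good $\ell\le y$, the events $\ell\mid\Delta$ have probabilities $n_\ell/\ell+O(\ell^{-2})$, and they are pairwise independent up to negligible errors. The logarithm of the product of these primes has mean $O(\delta\log r)$. Markov's inequality gives the first assertion when $\delta$ is small.

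By \eqref{eq:SW}, the number of medium prime divisors has mean $(1-\varepsilon)\log\log R+O(1)$. The number of smaller good prime divisors has mean at most $2m\varepsilon\log\log R+O(1)$. Chebyshev's inequality gives the rest.
\end{proof}

We next define a weight that records the congruences satisfied by $P_{\tau_\gamma A}$. Let $P$ be a monic integer polynomial of degree $m$, and let $\ell_0<\ell\le y$.

If $\ell$ is good, call a root $a\in\F_\ell$ of $P_A$ \emph{split} when $a^2-4$ is a square. Set
$$\phi_{A,\ell}(P)=\begin{cases}1&\text{if $P$ and $P_A$ have no common root in $\F_\ell$,}\\2&\text{if they have exactly one, and it is split,}\\0&\text{otherwise.}\end{cases}$$
If $\ell$ is bad, let $\phi_{A,\ell}(P)$ be a product over the ramified pairs $(\ell,a)$. The factor is $2$ when $P(a)$ lies in the class of $A$, and $0$ otherwise. Finally put
$$\nu_A(P)=L(1,\chi)^{-1}\prod_{\ell_0<\ell\le y}\phi_{A,\ell}(P),\qquad\mu_A=\frac{2^\rho}{H^mL(1,\chi)}.$$
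Both depend only on the equivalence class of $A$. For a typical pair, (T3) and \eqref{eq:ideal} give
\begin{equation}\label{eq:nu}
H^{-m}\nu_A(P_{\tau_\gamma A})=2^{\omega(A,\gamma)}\mu_A.
\end{equation}

\subsection{Coincidences within an equivalence class}\label{ss:within}
Fix $A$ satisfying (T1). Its centralizer in $\Sp$ is the torus $T$ of elements of $L$ with $\alpha\bar\alpha=1$. Let $W_\ell=T(\Q_\ell)\cap\cO_\ell^\times$, and let $\mathbb A$ be the adeles of $\Q$. Consider the compact abelian group
$$\mathcal T=T(\Q)\backslash T(\mathbb A)/{\textstyle\prod_\ell}W_\ell.$$
An ideal $\fa$ supported at good primes is represented by an idele $\alpha$. Let $[\fa]\in\mathcal T$ be the class of $\bar\alpha/\alpha$.

Let $\Omega\subset T(\R)$ consist of the elements whose archimedean absolute values all lie in $[1/C,C]$, for a large constant $C$. A \emph{cell} is a translate of the image of $\Omega$ in $\mathcal T$. A \emph{medium ideal} is a prime of $L$ whose norm is a medium prime.

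\begin{lemma}\label{lem:cell}
For every cell $E$, the sum of $1/\Nm\fp$ over the medium ideals with $[\fp]\in E$ is $O(\mu_A\log\log R)$.
\end{lemma}

\begin{proof}
We first compute volumes. Give $T$ the invariant rational volume form that is the quotient of the lattice volume forms of $\cO$ and $\fo$ under the norm map. Multiply its $\ell$-adic measure by the Euler factor $L_\ell(1,\chi)$. The Tamagawa number of $T$ is $2$ \cite{On}, so $T(\Q)\backslash T(\mathbb A)$ has volume $2L(1,\chi)$.

By Proposition~\ref{prop:control}, $|\disc s_A|\asymp H^{4m-2}$ and $|\disc P_A|\asymp H^{2m-2}$. So $\Omega$ has volume
$$\asymp|\disc P_A/\disc s_A|^{1/2}\asymp H^{-m}.$$
The volume of $W_\ell$ is
$$L_\ell(1,\chi)\,[\fo_\ell^\times:\Nm_{L/K}\cO_\ell^\times]\,\frac{\operatorname{vol}\cO_\ell^\times}{\operatorname{vol}\fo_\ell^\times}.$$
This equals $1$ at good primes. It is $\asymp1$ for $\ell\le\ell_0$, since all squares are norms. At the other bad primes it is $1+O(1/\ell)$, multiplied by $2$ for each ramified pair. Indeed, the unit norms have index two in a local factor of $\fo_\ell$ where $u\equiv\pm2$, and index one in the other factors. By (T1), a fixed smooth majorant of $\Omega$ therefore periodizes to a function $\Psi\ge\mathbf 1_E$ on $\mathcal T$ with mean $\asymp\mu_A$.

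Expand $\Psi$ in the characters $\psi$ of $\mathcal T$. By smoothness, its coefficients are $\ll_j\mu_A(1+|\psi_\infty|)^{-j}$ for every $j$, where $\psi_\infty$ is the archimedean parameter. Only $O(1)$ algebraic units of bounded degree have all their conjugates bounded, so periodized bump functions are bounded. Bessel's inequality for such a function shows that only $O(1/\mu_A)=H^{O(1)}$ characters have $\psi_\infty$ in a given unit ball.

By Hilbert's Theorem 90, each $\psi\ne1$ gives a non-trivial Hecke character $\alpha\mapsto\psi(\bar\alpha/\alpha)$ of $L$. It is trivial on $\R_{>0}$ and on every $\cO_\ell^\times$, so its conductor has norm $H^{O(1)}$. Apply \eqref{eq:SW}, with $B'$ large, to the characters with $|\psi_\infty|\le\log R$, and use the decay of the coefficients for the others. Together the non-trivial characters contribute $O(\mu_A)$. The trivial character contributes $O(\mu_A\log\log R)$.
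\end{proof}

For a typical pair $(A,\gamma)$, let $J(A,\gamma)$ be the number of typical pairs $(A',\gamma')$ such that
$$s_{A'}=s_A\qquad\text{and}\qquad P_{\tau_{\gamma'}A'}=P_{\tau_\gamma A}.$$
These equations and (T3) force $A'$ to be equivalent to $A$.

\begin{proposition}\label{prop:within}
Summing over the $\gamma$ for which $(A,\gamma)$ is typical, we have
$$\sum_\gamma2^{-\omega(A,\gamma)}J(A,\gamma)\ll r^{2m}\Bigl(M(A)\mu_A+(\log R)^{-(1-2\varepsilon)\log2}\Bigr).$$
\end{proposition}

\begin{proof}
Let $(A',\gamma')$ be counted by $J(A,\gamma)$, and let $\fg,\fg'$ be the two ideals. By \eqref{eq:ideal} they have the same relative norm. Taking $\fb$ to be their greatest common divisor, we get
$$\fg=\fa\fb,\qquad\fg'=\bar\fa\fb.$$
Let $Y$ be the rational linear map with $YA=A'Y$ and $Y\gamma=\gamma'$. By \eqref{eq:rankone}, the numbers $\langle A^j\gamma,\gamma\rangle$ and $\langle A'^j\gamma',\gamma'\rangle$ agree, so $Y$ is symplectic. By (T2), both $Y$ and $Y^{-1}$ are bounded.

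\emph{Step 1: given $(A,\gamma)$ and $\fa$, there are $O(1)$ pairs $(A',\gamma')$.}
The lattice $Y^{-1}\Lambda$ equals $\fg'^{-1}\gamma$ at good primes. By (T3) it equals $\cO\gamma$ at bad primes above $\ell_0$, and contains $\cO\gamma$ with bounded index at the remaining primes. So there are $O(1)$ possibilities for it. Two maps $Y$ that give the same lattice differ by a bounded automorphism of $\Lambda$. Finally, $Y$ determines $\gamma'$ and the matrix $A'$, which occurs $O(1)$ times in $\cA$.

\emph{Step 2: one of $\fa,\fb$ has no medium factor.}
The ideal $\fg$ has $O(1)$ prime factors over primes greater than $y$. If it has $j$ medium factors, there are $O(2^{\omega(A,\gamma)-j})$ factorizations of this kind. By Step 1 and (T4), they contribute the second term of the bound.

\emph{Step 3: for fixed $A'$, the classes $[\fa]$ and $[\fb]$ lie in $O(1)$ cells.}
Fix one of the maps $Y$, say $Y_0$. Every other one is $Y_0t$ with $t\in T(\Q)$. At good primes, the ideal of $t$ is $\bar\fa/\fa$ times a fixed ideal. At a bad prime, $t$ carries $\cO_\ell\gamma$ to $\cO_\ell Y_0^{-1}\gamma'$. By (T3), these lattices have $O(1)$ possibilities over all bad primes together, and each possibility determines $t$ modulo the groups $W_\ell$. At infinity, $t$ lies in $\Omega$ by (T2). Since $t$ is trivial in $\mathcal T$, the class $[\fa]$ lies in $O(1)$ cells.

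Next write $\gamma=\alpha\gamma_0$, where $(A,\gamma_0)$ is a fixed typical pair and $\alpha\in L^\times$. The same reasoning, applied to $\bar\alpha/\alpha\in T(\Q)$, puts $[\fg]$ in $O(1)$ cells. Hence $[\fb]=[\fg][\fa]^{-1}$ also lies in $O(1)$ cells.

\emph{Step 4: both $\fa$ and $\fb$ have a medium factor.}
Fix $A'$. By Step 3 the two ideals play symmetric roles, so we may assume that $\Nm\fa\le\Nm\fb$. Then $\Nm\fa\le r^mH^{O(1)}$. Let $\omega(\fa)$ count the prime factors of $\fa$ over primes up to $y$. By (T3), $\omega(A,\gamma)=\omega(\fa)+\omega(\fb)$.

The lattice $\fa\Lambda$ is invariant under $A$, and every non-zero vector in it is cyclic. So its successive minima agree up to a factor $H^{O(1)}$, and it has a basis of length at most $r^{1/2}H^{O(1)}$. Apply Lemma~\ref{lem:sieve} to it. For good $\ell$, let $Z_\ell$ be the union of the images of $\fp\fa\Lambda$ with $\Nm\fp=\ell$, and put $\phi_\ell=\frac12$ on $Z_\ell$. Using (T4), we obtain
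\begin{equation}\label{eq:inner}
\sum_{\gamma\in\fa\Lambda,\ (A,\gamma)\ \mathrm{typical}}2^{-\omega(\fb)}\ll\frac{r^{2m}}{\Nm\fa}\,e^{-\Theta},\qquad\Theta=\sum_{\ell\le y,\ \ell\ \mathrm{good}}\frac{n_\ell}{2\ell}.
\end{equation}

It remains to sum $2^{-\omega(\fa)}/\Nm\fa$ over the ideals $\fa$ that occur. Let $\Theta_1\asymp\log\log R$ be the part of $\Theta$ that comes from medium primes. Fix the non-medium part of $\fa$, and suppose that $\fa$ has $j\ge1$ medium factors. Order these factors and sum over the last one first. By Step 3 its class is confined to $O(1)$ cells. Lemma~\ref{lem:cell} therefore bounds the sum over the medium factors by $O(\mu_A\Theta_1^j/j!)$. Summing over $j$ gives $O(\mu_Ae^{\Theta_1})$.

The factors over primes up to $z$ contribute at most $e^{\Theta-\Theta_1}$. Those over primes greater than $y$ contribute at most
$$\prod_{y<\ell\le r^{2m}}(1-1/\ell)^{-2m}=O(1).$$
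So the sum over $\fa$ is $O(\mu_Ae^\Theta)$. Together with \eqref{eq:inner} and Step 1, this gives $O(r^{2m}\mu_A)$ for each of the $M(A)$ choices of $A'$.
\end{proof}

\subsection{Coincidences between different polynomials}\label{ss:between}
For $A\in\cA$, let $\mathcal P_A$ be the set of polynomials $P_{\tau_\gamma A_1}$ that arise from typical pairs $(A_1,\gamma)$ with $A_1$ equivalent to $A$.

\begin{proposition}\label{prop:between}
We have
$$\sum_{\substack{A,A'\in\cA\\ s_A\ne s_{A'}}}\ \sum_{P\in\mathcal P_A\cap\mathcal P_{A'}}\nu_A(P)\,\nu_{A'}(P)\ll|\cA|^2R^m.$$
\end{proposition}

\begin{proof}
We may assume that $A$ and $A'$ satisfy (T1). Identify $P$ with its $m$ non-leading coefficients, which lie in a ball of radius $O(R)$. Apply Lemma~\ref{lem:sieve} with $\phi_\ell=\phi_{A,\ell}\phi_{A',\ell}$. The special primes are those that are bad for $A$ or for $A'$. For the other primes, $Z_\ell$ consists of the $P$ that vanish at a root of $P_AP_{A'}$ in $\F_\ell$. Condition (T4) gives $d(P)\le r^{1/10}$.

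Since $m\ge2$, the values of $P$ at two distinct points of $\F_\ell$ are independent. Put $D=\operatorname{Res}(P_A,P_{A'})$, $n=P_A(2)P_A(-2)$ and $n'=P_{A'}(2)P_{A'}(-2)$. These are non-zero integers of size $H^{O(1)}$. If $\ell$ is not special and $\ell\nmid D$, then
$$\mathbb E\phi_\ell=1+\frac{a_\ell+a'_\ell}\ell+O(\ell^{-2}).$$
If $\ell$ divides both $n$ and $n'$, then $\mathbb E\phi_\ell\le16$. In every other case $\mathbb E\phi_\ell\le1+C/\ell$. By (T1) and \eqref{eq:L}, the inner sum is
$$\ll R^m\,16^{\omega(\gcd(n,n'))}\prod_{\ell\mid D}(1+C/\ell).$$

By the Cauchy--Schwarz inequality, it is enough to show that each of the last two factors has bounded mean square. These mean squares are at most
$$\sum_dC^{\omega(d)}\operatorname{Prob}(d\mid n)^2\qquad\text{and}\qquad\sum_d\frac{C^{\omega(d)}}d\operatorname{Prob}(d\mid D,\ D\ne0),$$
where $d$ is squarefree. By Lemma~\ref{lem:mod}(1), the terms with $d\le\sqrt b$ are dominated by the convergent series $\sum C^{\omega(d)}d^{-2}$. By the same lemma and the divisor bound, the remaining terms add up to at most $b^{-1/2}H^{o(1)}$.
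\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:main}]
By Lemma~\ref{lem:good}, there are $\gg|\cA|r^{2m}$ typical pairs with $M_1\le M(A)\le M_2$. For these $A$, the hypothesis on $M_1$ and \eqref{eq:L} show that the first term in Proposition~\ref{prop:within} dominates. By Markov's inequality and \eqref{eq:nu}, at least half of these pairs satisfy
\begin{equation}\label{eq:major}
J(A,\gamma)\le C\,M(A)H^{-m}\nu_A(P_{\tau_\gamma A}).
\end{equation}
Let $\mathcal E$ be the set of those that do. Then $|\mathcal E|\gg|\cA|H^{-m}R^m$.

We count the ordered pairs of elements of $\mathcal E$ that give the same polynomial. By \eqref{eq:major}, an equivalence class contributes at most $CM(A)H^{-m}\nu_A(P)$ elements of $\mathcal E$ with a given polynomial $P$. So Proposition~\ref{prop:between} bounds the number of coincidences with $s_A\ne s_{A'}$ by
$$O(|\cA|^2H^{-2m}R^m).$$
By (T4), \eqref{eq:L} and \eqref{eq:nu}, a typical pair has $\nu_A(P_{\tau_\gamma A})\ll(\log R)^{\log2+5m\varepsilon}$. So the number of coincidences with $s_A=s_{A'}$ is
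$$O\bigl(|\mathcal E|\,M_2H^{-m}(\log R)^{\log2+5m\varepsilon}\bigr).$$
By the Cauchy--Schwarz inequality, the number of distinct polynomials is at least $|\mathcal E|^2$ divided by the sum of these two quantities. This is the stated bound.
\end{proof}

\subsection{The choice of family}\label{ss:end}

\begin{proof}[Proof of Part (2)]
Given a large $R$, define $H$ by $H^m=(\log R)^{\log2-5m\varepsilon}$. Let $\cG$ consist of one fixed prefix. Take $b=H^\kappa$ with $\kappa$ small, and choose $b'$ so that the height is $H$. Then $|\cA|\asymp H^m$.

Write $A=\tau_\beta A_1$. There are $O(H^{16m^2\kappa})$ choices of $A_1$, and each comes from a controlled word. By \eqref{eq:norm} for $A_1$, the polynomial $s_A$ determines the relative norm of $\beta$ in the field $L_1=\Q[x]/(s_{A_1})$. Embed $\Lambda$ equivariantly in the integers of $L_1$, in such a way that $\beta$ has conjugates of size $H^{O(1)}$. Then $\beta$ divides a prescribed non-zero integer of size $H^{O(1)}$. This leaves $H^{o(1)}$ choices for its ideal, and $(\log H)^{O(1)}$ choices of a generator. Hence $M(A)\le H^{17m^2\kappa}$.

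Apply Proposition~\ref{prop:main} with $\theta=1$, $M_1=1$ and $M_2=H^{17m^2\kappa}$. It gives
$$N(R)\gg R^m(\log R)^{-10m\varepsilon-17m\kappa}.$$
Both $\varepsilon$ and $\kappa$ can be taken arbitrarily small.
\end{proof}

\begin{proof}[Proof of Part (3)]
Take $\cG$ from Proposition~\ref{prop:surplus}, and put $b=b'=G$. Then $H=G^{16m+3}$. There is a fixed $\sigma'>0$ such that
$$H^{m+\sigma'}\le|\cA|\le H^{O(1)},\qquad M(A)\le|\cA|H^{-\sigma'}.$$
The lower bound on $|\cA|$ comes from \eqref{eq:size}. The upper bound holds because the matrices have entries of size $O(H)$. The bound on $M(A)$ holds because the trace of $A$ is a non-constant polynomial in the variable letters, so that it takes any given value with probability $O(1/b)$.

Cover $[1,|\cA|H^{-\sigma'}]$ by a bounded number of intervals $[M_1,M_2]$, each with $M_2=M_1H^{\sigma'/2}$ and $M_2\le|\cA|H^{-\sigma'}$. Let $\theta$ be the reciprocal of this bound. One of the intervals contains $M(A)$ for at least $\theta|\cA|$ members. For that interval, define $R$ by
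$$(\log R)^{\log2+5m\varepsilon}=|\cA|/M_2.$$
The right side lies between $H^{\sigma'}$ and $H^{O(1)}$. So \eqref{eq:range} holds, and $R$ tends to infinity with $G$. If $\varepsilon$ is a small enough constant, then
$$\frac{H^m}{M_1}\le H^{-\sigma'/2}\,\frac{|\cA|}{M_2}\le(\log R)^{\log2-5m\varepsilon}.$$
Proposition~\ref{prop:main} now gives $N(R)\gg R^m$, with a constant that does not depend on $G$.
\end{proof}

All three parts of Theorem~\ref{thm:main} are now proved.

\section{Applications}\label{sec:app}

We apply the theorem first to Salem numbers, and then to the position of the conjugates in general. Let $S_{g,n}$ be the surface of genus $g$ with $n$ punctures, and suppose that $m=3g-3+n\ge2$. In its principal stratum, where all zeros are simple and each puncture is a simple pole, the symplectic polynomial has degree $2m$.

\begin{corollary}\label{cor:salem}
Consider the Salem numbers of degree $6g-6+2n$ that are at most $R$. Let $\pi(R)$ be the proportion of them that are dilatations of pA maps of $S_{g,n}$. Then
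$$\limsup_{R\to\infty}\pi(R)>0,$$
and $\pi(R)\ge(\log R)^{-\varepsilon}$ for every $\varepsilon>0$ and all large $R$.

For $g\ge2$, the same holds for Salem numbers of degree $2g$ and pA maps in any given component of a stratum of Abelian differentials of genus $g$.
\end{corollary}

\begin{proof}
Let $U$ consist of the polynomials whose roots are simple and lie on the unit circle. This set is open among real palindromic polynomials. An irreducible integer polynomial of shape $U$ is the minimal polynomial of a Salem number of degree $2m$, and every such minimal polynomial has shape $U$. There are $O(R^m)$ of them with $\lambda\le R$; the exact asymptotics are in \cite{GG}. Apply Theorem~\ref{thm:main}.
\end{proof}

\begin{corollary}\label{cor:signature}
Let $\cQ$ be as in Theorem~\ref{thm:main}.
\begin{enumerate}
\item Every real monic palindromic polynomial of degree $2m-2$ is a limit of polynomials
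$$\frac{s(x)}{(x-\lambda)(x-\lambda^{-1})},$$
where $s(x)$ is the minimal polynomial of the dilatation $\lambda$ of a pA map in $\cQ$.
\item Let $r_1+2r_2=m$, with $r_1\ge1$ and $r_2\ge0$. Some pA map in $\cQ$ has a trace field $\Q(\lambda+\lambda^{-1})$ with $r_1$ real places and $r_2$ complex places.
\end{enumerate}
\end{corollary}

\begin{proof}
For (1), let $U$ shrink to the given polynomial. For (2), let $U$ be a small neighborhood of $x^{m-1}P(x+x^{-1})$, where $P$ is real and monic of degree $m-1$, with simple roots of which exactly $r_1-1$ are real. The minimal polynomial of $\lambda+\lambda^{-1}$ then has degree $m$ and exactly $r_1$ real roots.
\end{proof}

\begin{thebibliography}{DGZZ}
\bibitem[BRW]{BRW} H. Baik, A. Rafiqi, C. Wu, \emph{Is a typical bi-Perron number a pseudo-Anosov dilatation?}, arXiv:1612.03084.
\bibitem[BBK]{BBK} J. Birman, P. Brinkmann, K. Kawamuro, \emph{Polynomial invariants of pseudo-Anosov maps}, arXiv:1001.5094.
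\bibitem[BF]{BF} J. Bourgain, E. Fuchs, \emph{A proof of the positive density conjecture for integer Apollonian circle packings}, J. Amer. Math. Soc. 24 (2011).
\bibitem[DGZZ]{DGZZ} V. Delecroix, \'E. Goujard, P. Zograf, A. Zorich, \emph{Contribution of one-cylinder square-tiled surfaces to Masur--Veech volumes}, arXiv:1903.10904. The equidistribution theorem is proved in their \emph{Enumeration of meanders and Masur--Veech volumes}, arXiv:1705.05190.
\bibitem[DK]{DK} M. Dodge, K. Kawamuro, \emph{Polynomial invariants of pseudo-Anosov maps (Addendum)}, arXiv:2610.28959.
\bibitem[Ek]{Ek} T. Ekedahl, \emph{An infinite version of the Chinese remainder theorem}, Comment. Math. Univ. St. Paul. 40 (1991).
\bibitem[EM]{EM} A. Eskin, M. Mirzakhani, \emph{Counting closed geodesics in moduli space}, J. Mod. Dyn. 5 (2011).
\bibitem[Fr]{Fr} D. Fried, \emph{Growth rate of surface homeomorphisms and flow equivalence}, Ergodic Theory Dynam. Systems 5 (1985).
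\bibitem[GM]{GM} F. Gardiner, H. Masur, \emph{Extremal length geometry of Teichm\"uller space}, Complex Variables Theory Appl. 16 (1991).
\bibitem[GG]{GG} F. G\"otze, A. Gusakova, \emph{On the distribution of Salem numbers}, arXiv:1904.03068.
\bibitem[GS]{GS} B. Green, K. Soundararajan, \emph{Covering integers by $x^2+dy^2$}, 2024.
\bibitem[IK]{IK} H. Iwaniec, E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.
\bibitem[La]{La} S. Lang, \emph{Algebraic Number Theory}, 2nd ed., Springer, 1994.
\bibitem[LL]{LL} E. Lanneau, L. Liechti, \emph{Trace field degrees in the Torelli group}, arXiv:2405.17194.
\bibitem[Ma]{Ma} D. Margalit, \emph{Problems, questions, and conjectures about mapping class groups}, arXiv:1806.08773.
\bibitem[On]{On} T. Ono, \emph{On the Tamagawa number of algebraic tori}, Ann. of Math. 78 (1963).
\bibitem[Pa]{Pa} J. Pankau, \emph{Salem number stretch factors and totally real fields arising from Thurston's construction}, arXiv:1711.06374.
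\bibitem[Sh]{Sh} H. Shin, \emph{Algebraic degrees of stretch factors in mapping class groups}, arXiv:1401.1836.
\bibitem[Ste]{Ste} R. Steinberg, \emph{Regular elements of semisimple algebraic groups}, Publ. Math. IH\'ES 25 (1965).
\bibitem[St1]{St1} B. Strenner, \emph{Algebraic degrees of pseudo-Anosov stretch factors}, arXiv:1506.06412.
\bibitem[St2]{St2} B. Strenner, \emph{Galois conjugates of pseudo-Anosov stretch factors are dense in the complex plane}, arXiv:1702.05424.
\bibitem[Th]{Th} W. Thurston, \emph{On the geometry and dynamics of diffeomorphisms of surfaces}, Bull. Amer. Math. Soc. 19 (1988).
\bibitem[Zo]{Zo} A. Zorich, \emph{Explicit Jenkins--Strebel representatives of all strata of Abelian and quadratic differentials}, J. Mod. Dyn. 2 (2008).
\end{thebibliography}

\end{document}
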